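\documentclass[11pt,twoside]{amsart}
\usepackage[a4paper,left=28mm,right=28mm,top=28mm,bottom=34mm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Dia}{\mathsf{Dia}}
\newcommand{\Cat}{\mathsf{Cat}}
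\newcommand{\Catex}{\mathsf{Cat}^{\mathrm{ex}}_\infty}
\newcommand{\TDer}{\mathsf{TDer}}
\newcommand{\DBimodrqr}{\mathsf{DBimod}^{\mathrm{rqr}}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbb{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\holim}{holim}

\title{Rectification of triangulated derivators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A triangulated derivator axiomatizes the homotopy categories of finite diagrams in a pretriangulated dg category or a stable $\infty$-category. We determine the cardinalities for which these two-dimensional data can always be rectified. Every triangulated derivator of size at most $\aleph_2$ comes from a stable $\infty$-category, which is unique if the size is at most $\aleph_1$. Both bounds are sharp. In particular, there is a triangulated derivator whose underlying triangulated category is not topological.

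As applications, we show that the derivator axioms imply every first-order property of coherent finite diagrams in stable $\infty$-categories, and that the algebraic $K$-groups extend to triangulated derivators of any size, with a localization sequence. We also show that every well generated triangulated derivator on all small categories comes from a presentable stable $\infty$-category.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $\cA$ be a pretriangulated dg category over a field $\Bbbk$. Imamura \cite{Ima} shows that a substantial part of the homotopy theory of $\cA$ can be developed by formal methods, using the bicategory $\DBimodrqr$ of quasi-functors. For instance, the homotopy coherent diagrams of shape $J$ in $\cA$ form the category $\DBimodrqr(\Bbbk J,\cA)$. As $J$ varies, these categories form the \emph{derivator} of $\cA$; see \cite{GSS}. More generally, a stable $\infty$-category $\cC$ has a derivator
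\[ \Der(\cC)\colon J\longmapsto \Ho\Fun(J,\cC). \]
The formal properties of this $2$-functor on finite shapes $J$ are the axioms of a \emph{triangulated derivator} \cite{Fra,Mal}. The notion goes back to Grothendieck, Heller \cite{Hel88} and Keller \cite{Kel}. It offers an enhancement of triangulated categories that uses only categories, functors and natural transformations.

We call $\cC$ a \emph{model} of a triangulated derivator $\D$ if $\Der(\cC)\simeq\D$. Three questions measure how faithful the formal approach is.
\begin{enumerate}
\item Does every triangulated derivator have a model?
\item Is the model determined by the derivator?
\item Is its algebraic $K$-theory determined by the derivator?
\end{enumerate}

The positive results on (1) and (2) that we know of use more than finite diagrams up to equivalence. Renaudin \cite{Ren} embeds combinatorial model categories in derivators defined on all small categories. Arlin \cite{Arl,ArlT} proves an embedding theorem, a Whitehead theorem and a $2$-categorical form of Brown representability for prederivators, again using infinite shapes for the reconstruction. The approach of \cite{FKR} uses the strict structure of a prederivator, which is not invariant under equivalence.

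The known results on (3) are mostly negative. Maltsiniotis \cite{Mal} defined a $K$-theory of triangulated derivators and conjectured that it agrees with Quillen's and satisfies localization. Muro and Raptis \cite{MR11} showed that these two conjectures are incompatible. Moreover, the $K$-theory \emph{space} does not factor coherently through derivators up to equivalence \cite{TV,MR17}.

The purpose of this paper is to answer the three questions.

\vspace{1em}\noindent\textbf{Results of this paper.}
The \emph{size} of a triangulated derivator is the least infinite cardinal bounding the number of morphisms in a skeleton of its underlying category. The size of $\cC$ is the size of $\Der(\cC)$.

\begin{introthm}[Theorems \ref{thm:lift} and \ref{thm:exist}]\label{A}
\leavevmode
\begin{enumerate}
\item Every triangulated derivator of size at most $\aleph_2$ has a model.
\item Let $\cC,\cC'$ be stable $\infty$-categories, with $\cC$ of size at most $\aleph_1$. Then every exact morphism $\Der(\cC)\to\Der(\cC')$ is induced by an exact functor. In particular, $\Der(\cC)\simeq\Der(\cC')$ implies $\cC\simeq\cC'$.
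\end{enumerate}
\end{introthm}

Stable $\infty$-categories with $\Q$-linear homotopy category are the same as pretriangulated dg categories over $\Q$ (cf.\ \cite{Coh}). So for $\Q$-linear derivators, Theorem \ref{A} produces dg categories and quasi-functors.

Neither bound can be improved. We call a triangulated category \emph{topological} if it is equivalent to the homotopy category of a stable $\infty$-category.

\begin{introthm}[Theorems \ref{thm:nomodel} and \ref{thm:twomodels}]\label{B}
\leavevmode
\begin{enumerate}
\item There is a $\Q$-linear triangulated derivator of size $\aleph_3$ whose underlying triangulated category is not topological.
\item There are two pretriangulated dg categories over $\Q$ of size $\aleph_2$ that have equivalent derivators but are not equivalent as $\infty$-categories.
\end{enumerate}
\end{introthm}

All of this is proved in ZFC. The next two consequences of Theorem \ref{A} involve no restriction on size. The first says that no first-order axiom is missing from the theory of derivators.

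\begin{introcor}[Corollary \ref{cor:complete}]
A first-order sentence that holds in $\Der(\cC)$ for all stable $\infty$-categories $\cC$ holds in every triangulated derivator.
\end{introcor}

The second shows that the agreement and localization properties sought by Maltsiniotis can be achieved together for the $K$-\emph{groups}.

\begin{introthm}[Theorems \ref{thm:invariants} and \ref{thm:K}]\label{D}
There are functors $K_n$, $n\ge0$, from triangulated derivators to abelian groups, invariant under isomorphism of exact morphisms, such that:
\begin{enumerate}
\item $K_n(\Der(\cC))\cong K_n(\cC)$, naturally in the stable $\infty$-category $\cC$;
\item every Verdier quotient of triangulated derivators yields a long exact sequence.
\end{enumerate}
The analog of (1) holds for every abelian-group-valued invariant of stable $\infty$-categories that commutes with filtered colimits.
\end{introthm}

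Finally, when all small shapes are allowed, the bounds on size can be replaced by a condition on generators.

\begin{introthm}[Theorem \ref{thm:large}]\label{E}
A triangulated derivator on all small categories whose underlying category is well generated is the derivator of a presentable stable $\infty$-category.
\end{introthm}

Theorem \ref{E} is the result closest to the work of Renaudin and Arlin. For finite shapes, one cannot evaluate the derivator on a candidate model, and Theorem \ref{B} shows that this is a real obstacle.

Our construction adapts several known ideas. The cell attachments follow Brown's proof of representability for countable functors on finite complexes \cite{Bro62}. We combine them with Thomason's Dwyer maps \cite{Tho}, a cofibration category of diagrams in the spirit of Szumi\l{}o \cite{Szu}, and the approximation argument of Waldhausen and Cisinski \cite{Wal,Cis10}. That cardinality controls representability on finite objects is familiar from \cite{CKN}. Rizzardo and Van den Bergh \cite{RV} obtained a triangulated category without a model by gluing along a partially coherent bimodule. Zhang \cite{Zha} constructs non-topological triangulated categories whose thick subcategories on few generators are algebraic. The point of Theorem \ref{B}(1) is that the example carries a derivator.

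\vspace{1em}\noindent\textbf{Outline.}
Section \ref{sec:prelim} collects facts on derivators. Section \ref{sec:posets} attaches an $\infty$-category to a diagram in a derivator and gives a criterion for it to be a model. Theorem \ref{A} is proved in Section \ref{sec:models}, Theorem \ref{D} in Section \ref{sec:K}, and Theorem \ref{B} in Section \ref{sec:examples}. Section \ref{sec:large} treats infinite shapes.

\section{Preliminaries on derivators}\label{sec:prelim}

Let $\Dia$ be either the $2$-category of finite posets, as in \cite{Fra}, or that of finite direct categories, as in \cite{Mal}. All proofs apply to both. We write $e$ for the terminal category, and regard an object $j\in J$ as a functor $e\to J$.

A \emph{prederivator} is a $2$-functor $\D\colon\Dia^\op\to\Cat$, and a \emph{morphism} is a pseudonatural transformation. The functor induced by $u\colon J\to J'$ is written $u^*$, and $X_j=j^*X$. The formula $\Der(\cC)(J)=\Ho\Fun(J,\cC)$ defines a prederivator for every small $\infty$-category $\cC$, and in particular for every small category.

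\begin{definition}
A prederivator $\D$ is a \emph{triangulated derivator} if the following hold.
\begin{enumerate}
\item $\D$ sends finite coproducts to products.
\item A morphism of $\D(J)$ is invertible if it is so at every $j\in J$.
\item Each $u^*$ has a left adjoint $u_!$ and a right adjoint $u_*$. For $u\colon J\to e$ we write $\hocolim_J$ and $\holim_J$.
\item The canonical maps $\hocolim_{u/j}X\to(u_!X)_j$ and $(u_*X)_j\to\holim_{j/u}X$ are invertible.
\item The functor $\D([1]\times J)\to\D(J)^{[1]}$ is full and essentially surjective.
\item $\D(e)$ has a zero object, and an object of $\D([1]\times[1])$ is cartesian if and only if it is cocartesian.
\end{enumerate}
A morphism is \emph{exact} if it preserves zero objects and cocartesian squares.
\end{definition}

We use the following standard facts from \cite{Gro,GPS}, whose proofs involve only finite shapes. The categories $\D(J)$ are triangulated. The functors $u^*,u_!,u_*$ and the components of exact morphisms are exact. Left Kan extension along an opfibration commutes with base change. A cocartesian square gives a Mayer--Vietoris triangle, and hence is a weak pushout in $\D(e)$.

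\begin{lemma}\label{lem:basic}
Let $F\colon\D\to\D'$ be an exact morphism of triangulated derivators.
\begin{enumerate}
\item The objects $j_!x$, for $j\in J$ and $x\in\D(e)$, generate $\D(J)$ as a triangulated category.
\item For a strictly full triangulated subcategory $\cS\subseteq\D(e)$, the diagrams with values in $\cS$ form a triangulated derivator $\D_\cS$.
\item $F$ commutes with all $u_!$ and $u_*$.
\item If $F_e$ is a Verdier quotient, or an equivalence, then so is every $F_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(j_!x)_i\cong\bigoplus_{J(j,i)}x$. Order the objects of $J$ linearly, compatibly with the morphisms. If $Y$ vanishes before $j$, then the cone of $j_!Y_j\to Y$ vanishes before and at $j$. This proves (1).

If $Y$ has values in $\cS$, this argument uses only objects $x\in\cS$. As $u_!j_!x\cong(uj)_!x$, the functor $u_!$ preserves $\D_\cS$. Dually so does $u_*$, and (2) follows.

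(3) The formula for $j_!x$ shows that $F$ commutes with each $j_!$. Hence $u_!F\to Fu_!$ is invertible on the objects $j_!x$. This map extends to a modification between exact morphisms $\D(J\times-)\to\D'(J'\times-)$, so the objects on which it is invertible are closed under shifts and cones. Now apply (1). The case of $u_*$ is dual.

(4) The adjunction $j_!\dashv j^*$ descends to the quotients by the kernels of $F_e$ and $F_J$. Hence $\D(J)/\ker F_J\to\D'(J)$ is bijective on morphisms out of $j_!x$. By (1) it is fully faithful and essentially surjective. If $\ker F_e=0$, then $\ker F_J=0$.
\end{proof}

Let $\TDer$ be the $(2,1)$-category of triangulated derivators, exact morphisms and invertible modifications. By Lemma \ref{lem:basic}(3), it has filtered colimits, computed at each $J$. Let $\Catex$ be the $\infty$-category of small stable $\infty$-categories and exact functors. Since objects of $\Dia$ have finite nerves, the functor
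\[ \Der\colon\Catex\to\TDer \]
preserves filtered colimits.

A prederivator is a structure for a countable many-sorted first-order language. The sorts are the objects and the morphisms of each $\D(J)$. The symbols describe the category structures and the action of the functors and natural transformations of $\Dia$. Expressing adjoints by universal arrows, we see that the axioms above are first-order, as is the property of being a cocartesian square. Thus an elementary substructure of a triangulated derivator is a triangulated derivator, and its inclusion is exact. It is usually not full.

If $\D$ has size $\lambda$, then by Lemma \ref{lem:basic}(1) it is equivalent to a structure of cardinality at most $\lambda$. The L\"owenheim--Skolem theorem therefore gives the following, where \emph{countable} means of size $\aleph_0$.

\begin{lemma}\label{lem:LS}
Every triangulated derivator is an $\aleph_1$-filtered colimit in $\TDer$ of countable ones. If its size is $\aleph_{n+1}$, it is the colimit of a continuous chain, indexed by $\omega_{n+1}$, of triangulated derivators of size at most $\aleph_n$.
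\end{lemma}

\section{The cofibration category of finite posets over a diagram}\label{sec:posets}

Fix a triangulated derivator $\D$, a possibly infinite poset $\cP$, and a morphism of prederivators $\xi\colon\Der(\cP)\to\D$. We have $\Der(\cP)=\colim_P\Der(P)$, where $P$ runs over the finite full subposets. By the Yoneda lemma, $\xi$ thus amounts to objects $X_P\in\D(P)$ and isomorphisms $X_{P'}|_P\cong X_P$ satisfying the cocycle condition.

Let $\cG$ be the category of finite posets $K$ equipped with a monotone map $K\to\cP$. A diagram $K\colon J\to\cG$ with $J\in\Dia$ has a Grothendieck construction $\int K\in\Dia$. It comes with an opfibration $p\colon\int K\to J$ and a functor $v\colon\int K\to\cP$. Put
\[ \Phi_\xi(K)=p_!\,\xi(v)\in\D(J). \]
A map $K\to K'$ gives a functor $g\colon\int K\to\int K'$ over $J$ and $\cP$, and the counit of $g_!\dashv g^*$ gives $\Phi_\xi(K)\to\Phi_\xi(K')$. Base change along opfibrations and the compatibility of mates with pasting make this a morphism of prederivators
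\[ \Phi=\Phi_\xi\colon\Der(\cG)\to\D. \]
For an object $u\colon K\to\cP$ of $\cG$, we simply have $\Phi(K)=\hocolim_K\xi(u)$. By Lemma \ref{lem:basic}(3), for every exact morphism $F$ out of $\D$,
\begin{equation}\label{eq:natural}
F\circ\Phi_\xi\cong\Phi_{F\xi}.
\end{equation}

A morphism of $\cG$ is a \emph{weak equivalence} if $\Phi$ inverts it; we write $W$ for this class. It is a \emph{cofibration} if it is a \emph{Dwyer map}. This means that it is isomorphic to the inclusion of a downward closed subposet $A\subseteq B$ such that, for every $b\in B$, the set $A_{\le b}$ is empty or has a greatest element $r(b)$.

\begin{lemma}\label{lem:pushout}
Pushouts of cofibrations exist in $\cG$ and are cofibrations. The morphism $\Phi$ sends these pushout squares to cocartesian squares.
\end{lemma}

\begin{proof}
Let $A\subseteq B$ be a cofibration and $f\colon A\to A'$ a morphism. The pushout is $B'=A'\sqcup(B\setminus A)$. The two parts keep their orders, and $a'\le b$ holds exactly when $r(b)$ is defined and $a'\le fr(b)$. Thus $A'\subseteq B'$ is a cofibration.

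Let $M=\int(B\leftarrow A\to A')$, and let $q\colon M\to B'$ be the canonical map. The second assertion follows if $\hocolim_Mq^*\to\hocolim_{B'}$ is invertible. Pass to right adjoints and evaluate at $z\in B'$. We then have to show that $x\to\holim_{z/q}x$ is invertible for constant diagrams $x$. This holds whenever the identity of the poset $z/q$ is joined to a constant map by a zigzag of inequalities, because comparable maps induce the same morphism on homotopy limits of constant diagrams.

If $z\in B\setminus A$, then $z/q=B_{\ge z}$ has a least element. If $z\in A'$, then $z/q$ is the Grothendieck construction of
\[ \{b\in B\mid r(b)\text{ is defined and }fr(b)\ge z\}\longleftarrow\{a\in A\mid f(a)\ge z\}\longrightarrow A'_{\ge z}. \]
Let $\rho$ be the endomorphism that maps the left part to the middle part by $r$ and fixes the other parts. On the image of $\rho$, let $\rho'$ map the middle part to the right part by $f$ and fix the right part. These maps are monotone, and $\mathrm{id}\ge\rho\le\rho'\rho\ge z$.
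\end{proof}

\begin{proposition}\label{prop:cofib}
With these classes, $\cG$ is a category of cofibrant objects in the sense of \cite{Bro73}.
\end{proposition}

\begin{proof}
Weak equivalences satisfy two-out-of-three. Cofibrations are closed under composition and include the isomorphisms and the maps $\emptyset\to K$. By Lemma \ref{lem:pushout}, cofibrations and trivial cofibrations are stable under pushout. Let $Z$ be the poset $0<1>2<3>4$. Then $K\times\{0,4\}\subseteq K\times Z$ is a cofibration. The projection $K\times Z\to K$ is a weak equivalence by the criterion in the previous proof, since its comma posets are $K_{\ge a}\times Z$. So cylinders exist.
\end{proof}

Let $\cC_\xi=\cG[W^{-1}]$ be the $\infty$-categorical localization. We recall three facts valid for any category of cofibrant objects; see \cite{Bro73}, \cite[\S\S7.5--7.6]{Cis19} and \cite{Len}.
\begin{itemize}
\item Every morphism of $\Ho(\cC_\xi)$ has the form $s^{-1}f$, with $f$ in $\cG$ and $s\in W$.
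\item $\cC_\xi$ has finite colimits, and $\cG\to\cC_\xi$ preserves the initial object and pushouts of cofibrations.
\item For a finite direct category $J$, the functor $\Fun(J,\cG)\to\Ho\Fun(J,\cC_\xi)$ is the localization at the pointwise weak equivalences.
\end{itemize}
By the last fact, $\Phi$ descends to a morphism $\overline\Phi\colon\Der(\cC_\xi)\to\D$. Every span in $\cG$ is weakly equivalent to one with a cofibration as a leg. Hence $\overline\Phi$ preserves cocartesian squares by Lemma \ref{lem:pushout}. It also preserves the initial object.

\begin{definition}
We call $\xi$ \emph{saturated} if, for every $K\in\cG$ and every $\varphi\colon\Phi(K)\to y$ in $\D(e)$, there are a morphism $f\colon K\to L$ in $\cG$ and an isomorphism $\Phi(L)\cong y$ identifying $\Phi(f)$ with $\varphi$.
\end{definition}

\begin{proposition}\label{prop:saturated}
If $\xi$ is saturated, then $\cC_\xi$ is stable and $\overline\Phi\colon\Der(\cC_\xi)\to\D$ is an equivalence.
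\end{proposition}

\begin{proof}
We first show that $\overline\Phi_e$ is an equivalence. It is conservative, by the description of morphisms as fractions. It is essentially surjective, by saturation with $K=\emptyset$.

Given $\varphi\colon\Phi K\to\Phi K'$, apply saturation to $(\varphi,\mathrm{id})\colon\Phi(K\sqcup K')\to\Phi K'$. We get $(f,s)\colon K\sqcup K'\to L$ with $s\in W$ and $\overline\Phi(s^{-1}f)=\varphi$. So $\overline\Phi_e$ is full.

Let $f,g\colon K\to K'$ be morphisms of $\Ho(\cC_\xi)$ with the same image. Let $\iota\colon K'\to L$ be the pushout in $\cC_\xi$ of the fold map $K\sqcup K\to K$ along $(f,g)$. Then $\iota f=\iota g$. The image of this square is a weak pushout in $\D(e)$, so $\overline\Phi(\iota)$ has a retraction. By fullness and conservativity, $\iota$ is a split monomorphism. Thus $f=g$, and $\overline\Phi_e$ is faithful.

For $K\in\cC_\xi$, the space $\Map(K,\emptyset)$ is now nonempty. The free homotopy classes of maps from $S^n$ to it form the one-point set $\Hom(S^n\otimes K,\emptyset)$. Hence it is contractible, and $\cC_\xi$ is pointed. As $\overline\Phi$ commutes with suspension, $\Sigma$ is an equivalence on $\Ho(\cC_\xi)$. Since $\pi_n\Map(K,L)=\Hom(\Sigma^nK,L)$, it is an equivalence on $\cC_\xi$. Therefore $\cC_\xi$ is stable \cite[Corollary 1.4.2.27]{Lur}. Lemma \ref{lem:basic}(4) finishes the proof.
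\end{proof}

\section{Existence and uniqueness of models}\label{sec:models}

\subsection{Countable derivators}

Let $P$ be a finite poset and $X\in\D(P)$. A \emph{problem} for $(P,X)$ consists of a map $u\colon K\to P$ from a finite poset and a morphism $\varphi\colon\hocolim_Ku^*X\to y$. Given a problem, put
\[ P'=\textstyle\int(P\xleftarrow{u}K\to e). \]
Let $\infty\in P'$ be the point of $e$, and let $i\colon Q=P'\setminus\{\infty\}\to P'$ be the inclusion. The identity of $P$ and the map $u$ define a retraction $r\colon Q\to P$. A \emph{solution} is an object $X'\in\D(P')$ with isomorphisms $X'|_Q\cong r^*X$ and $X'_\infty\cong y$ that identify the canonical map $\hocolim_KX'|_K\to X'_\infty$ with $\varphi$.

\begin{lemma}\label{lem:attach}
Every problem has a solution $X'$. If $P'\subseteq\cP$ and $\xi$ restricts to $X'$ on $P'$, then the saturation condition holds for $u$ and $\varphi$.
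\end{lemma}

\begin{proof}
Put $Y=i_!r^*X$. Then $Y|_Q\cong r^*X$ and $Y_\infty\cong\hocolim_Ku^*X$. Complete $\varphi$ to a triangle $w\to Y_\infty\to y\to\Sigma w$, and let $X'$ be a cone of the adjoint morphism $\infty_!w\to Y$. As $\infty$ is maximal, $\infty_!w$ vanishes on $Q$ and has value $w$ at $\infty$. So $X'$ is a solution.

For the second assertion, let $L=\int(K\xleftarrow{\mathrm{id}}K\to e)$, mapped to $P'$ by $u$ on the left copy of $K$ and by the identity elsewhere. Then $\Phi(L)$ is the homotopy pushout of an isomorphism and $\varphi$. Hence the inclusion of the left copy of $K$ realizes $\varphi$.
\end{proof}

\begin{proposition}\label{prop:countable}
Every countable triangulated derivator has a model.
\end{proposition}

\begin{proof}
Starting from $P_0=\emptyset$, we construct finite posets $P_0\subseteq P_1\subseteq\cdots$, objects $X_n\in\D(P_n)$ and isomorphisms $X_{n+1}|_{P_n}\cong X_n$, by solving one problem at each step. A problem for $(P_n,X_n)$ is also a problem at every later stage. Up to isomorphism, each stage has only countably many problems. By a diagonal enumeration we can therefore arrange that every problem is eventually solved.

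Put $\cP=\bigcup_nP_n$. The objects $X_n$ and the chosen isomorphisms define a morphism $\xi\colon\Der(\cP)=\colim_n\Der(P_n)\to\D$. It is saturated by Lemma \ref{lem:attach}, so Proposition \ref{prop:saturated} applies.
\end{proof}

\subsection{Lifting morphisms}

Let $\cC$ be a stable $\infty$-category and $x\colon\cP\to\cC$ a functor. Taking colimits defines a functor
\[ h_x\colon\cG\to\cC,\qquad(u\colon K\to\cP)\mapsto\colim_Kxu. \]
Formally, $h_x$ is a left Kan extension along the opfibration over $\cG$ whose fibre over $K$ is $K$. Base change gives $\Der(h_x)\cong\Phi_{\Der(x)}$.

\begin{lemma}\label{lem:presentation}
Let $\cC$ have size $\lambda$. There are a poset $\cP$ of cardinality at most $\lambda$ and a functor $x\colon\cP\to\cC$ such that $h_x$ induces an equivalence $\cG[W^{-1}]\simeq\cC$, where $W$ is defined by $\xi=\Der(x)$.
\end{lemma}

\begin{proof}
Problems make sense for a functor $x_n\colon P_n\to\cC$ on an infinite poset, with $K$ still finite. To solve one, use $x_nr$ on $Q$ and the cocone corresponding to $\varphi$ on $K\cup\{\infty\}$. These glue, because the nerve of $P_n'$ is the union of the nerves of the two subposets. For the same reason we can solve any set of problems simultaneously, amalgamating the posets $P_n'$ along $P_n$.

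Start from $P_0=\emptyset$, and obtain $(P_{n+1},x_{n+1})$ by solving all problems for $(P_n,x_n)$ up to isomorphism. The union $\cP$ has cardinality at most $\lambda$, and $\Der(x)$ is saturated. By Proposition \ref{prop:saturated}, $\cG[W^{-1}]\to\cC$ is an exact functor of stable $\infty$-categories inducing an equivalence of homotopy categories. Hence it is an equivalence.
\end{proof}

The bound $\aleph_1$ enters through the next lemma.

\begin{lemma}\label{lem:diagram}
Let $\cP$ be a poset of cardinality at most $\aleph_1$ and $\cC$ an $\infty$-category. Every morphism $\xi\colon\Der(\cP)\to\Der(\cC)$ is isomorphic to $\Der(x)$ for some functor $x\colon\cP\to\cC$.
\end{lemma}

\begin{proof}
The groupoid of morphisms $\Der(\cP)\to\Der(\cC)$ is $\lim_P\tau_{\le1}\Map(P,\cC)$, while $\Map(\cP,\cC)=\lim_P\Map(P,\cC)$. Here $P$ runs over the finite full subposets, and limits are homotopy limits. The space of lifts of $\xi$ is therefore $\lim_PT_P$, where $T_P$ is a fibre of $\Map(P,\cC)\to\tau_{\le1}\Map(P,\cC)$. Each $T_P$ is nonempty and simply connected.

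Write $\cP$ as the union of a continuous chain of countable subsets $\cP_\alpha$, $\alpha<\omega_1$, and put $L_\alpha=\lim_{P\subseteq\cP_\alpha}T_P$. By cofinality, $L_\alpha$ is a sequential limit of simply connected spaces. It is nonempty and connected by the Milnor sequence. Hence every map $L_{\alpha+1}\to L_\alpha$ has nonempty fibres. Moreover $L_\beta=\lim_{\alpha<\beta}L_\alpha$ for limit ordinals $\beta$. Transfinite induction now gives a point of $\lim_\alpha L_\alpha=\lim_PT_P$.
\end{proof}

\begin{theorem}\label{thm:lift}
Let $\cC,\cC'$ be stable $\infty$-categories, with $\cC$ of size at most $\aleph_1$. For every exact morphism $F\colon\Der(\cC)\to\Der(\cC')$ there is an exact functor $f\colon\cC\to\cC'$ with $\Der(f)\cong F$. If $F$ is an equivalence, so is $f$.
\end{theorem}

\begin{proof}
Choose $x\colon\cP\to\cC$ as in Lemma \ref{lem:presentation}. By Lemma \ref{lem:diagram}, there is $x'\colon\cP\to\cC'$ with $\Der(x')\cong F\Der(x)$. By \eqref{eq:natural},
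\[ \Der(h_{x'})\cong\Phi_{F\Der(x)}\cong F\circ\Der(h_x). \]
In particular $h_{x'}$ inverts $W$, so $h_{x'}\simeq fh_x$ for a functor $f\colon\cC\to\cC'$. Each component of $\Der(h_x)$ is a localization of categories. Hence the isomorphism $\Der(f)\Der(h_x)\cong F\Der(h_x)$ descends uniquely to an isomorphism $\Der(f)\cong F$. It follows that $f$ is exact, and that it is an equivalence when $F_e$ is.
\end{proof}

\subsection{Uncountable derivators}

\begin{theorem}\label{thm:exist}
Every triangulated derivator of size at most $\aleph_2$ has a model.
\end{theorem}

\begin{proof}
The countable case is Proposition \ref{prop:countable}. Let $n\in\{0,1\}$, assume the result in size at most $\aleph_n$, and let $\D$ have size $\aleph_{n+1}$. Write $\D=\colim_\alpha\D_\alpha$ for a continuous chain as in Lemma \ref{lem:LS}. We lift this chain along $\Der\colon\Catex\to\TDer$ by transfinite recursion.

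Take any model $\cC_0$ of $\D_0$. Given $\cC_\alpha$, take any model $\cC_{\alpha+1}$ of $\D_{\alpha+1}$, and lift $\D_\alpha\to\D_{\alpha+1}$ by Theorem \ref{thm:lift}. This is possible because $\cC_\alpha$ has size at most $\aleph_1$. At a limit ordinal $\beta$, put $\cC_\beta=\colim_{\alpha<\beta}\cC_\alpha$. This extends the lift, since the chain is continuous and $\Der$ preserves filtered colimits. For the same reason, $\colim_\alpha\cC_\alpha$ is a model of $\D$.
\end{proof}

In the following we consider sentences in the language of Section \ref{sec:prelim} that are invariant under equivalence of prederivators. This only excludes statements such as those counting the objects in an isomorphism class.

\begin{corollary}\label{cor:complete}
A first-order sentence that holds in $\Der(\cC)$ for every countable stable $\infty$-category $\cC$ holds in every triangulated derivator.
\end{corollary}

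\begin{proof}
A triangulated derivator has a countable elementary substructure, and this has a model.
\end{proof}

\section{Application to algebraic $K$-theory}\label{sec:K}

Theorem \ref{thm:lift} does not assert that $f$ is unique. The next lemma shows that invariants commuting with filtered colimits cannot see the difference between two lifts.

\begin{lemma}\label{lem:phantom}
Let $E\colon\Catex\to\mathsf{Ab}$ preserve filtered colimits. If $f,g\colon\cC\to\cC'$ are exact functors with $\Der(f)\cong\Der(g)$, then $E(f)=E(g)$.
\end{lemma}

\begin{proof}
Choose $x\colon\cP\to\cC$ as in Lemma \ref{lem:presentation}. For a finite full subposet $P$, let $\cG_P\subseteq\cG$ consist of the posets over $P$, and put $\cC_P=\cG_P[W^{-1}]$. By Proposition \ref{prop:cofib}, the $\cC_P$ form a filtered diagram of finitely cocomplete $\infty$-categories and right exact functors. Its colimit is $\cC$. The full inclusion of $\Catex$ into finitely cocomplete $\infty$-categories has a left adjoint $\St$, and hence $\cC\simeq\colim_P\St(\cC_P)$.

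The hypothesis gives $fx|_P\simeq gx|_P$. Thus $fh_x\simeq h_{fx}$ and $gh_x\simeq h_{gx}$ are equivalent on $\cG_P$. So $f$ and $g$ become equivalent on $\cC_P$, and then on $\St(\cC_P)$. Since $E(\cC)=\colim_PE(\St(\cC_P))$, we get $E(f)=E(g)$.
\end{proof}

\begin{theorem}\label{thm:invariants}
Let $E\colon\Catex\to\mathsf{Ab}$ preserve filtered colimits. There is a functor $\overline E\colon\TDer\to\mathsf{Ab}$, unique up to isomorphism, that preserves $\aleph_1$-filtered colimits and satisfies $\overline E\circ\Der\cong E$.
\end{theorem}

\begin{proof}
For each countable $\D$, choose an equivalence $\Der(\cC)\simeq\D$ and put $\overline E(\D)=E(\cC)$. For an exact morphism $F$ between countable derivators, put $\overline E(F)=E(f)$, where $f$ is a lift given by Theorem \ref{thm:lift}. By Lemma \ref{lem:phantom}, this is well defined and functorial. The definition is also forced.

A morphism or a modification out of a countable derivator consists of countably many data subject to countably many equations. So countable derivators are $\aleph_1$-compact in $\TDer$. By Lemma \ref{lem:LS}, $\TDer$ is their completion under $\aleph_1$-filtered colimits, and $\overline E$ extends uniquely. Likewise, $\Catex$ is the completion of the countable stable $\infty$-categories under $\aleph_1$-filtered colimits. The functors $\overline E\circ\Der$ and $E$ agree on these and preserve such colimits, so they are isomorphic.
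\end{proof}

We apply this to Waldhausen's groups $E=K_n$, $n\ge0$, and write $K_n(\D)$ for the result. By the Gillet--Waldhausen theorem, the bounded derivator of an idempotent complete exact category then has Quillen's $K$-groups.

\begin{theorem}\label{thm:K}
Let $q\colon\D\to\D''$ be an exact morphism such that $q_e$ is a Verdier quotient with kernel $\cS$. Then there is a long exact sequence
\[ \cdots\to K_n(\D_\cS)\to K_n(\D)\to K_n(\D'')\to K_{n-1}(\D_\cS)\to\cdots\to K_0(\D'')\to0. \]
\end{theorem}

\begin{proof}
Suppose first that $\D$ is countable. Take a model $\cC$, and let $\cC'\subseteq\cC$ correspond to $\cS$. Then $\cC'$ is a model of $\D_\cS$, and $\cC/\cC'$ is a model of $\D''$ by Lemma \ref{lem:basic}(4). The sequence is the localization sequence of $\cC'\to\cC\to\cC/\cC'$ \cite{Wal}.

Consider a square between two such quotients $\D_1\to\D_1''$ and $\D_2\to\D_2''$, commuting up to isomorphism. Lift $\D_1\to\D_2$ to $\cC_1\to\cC_2$. The induced functors on subcategories and quotients lift the corresponding morphisms of derivators; for the quotients we use Lemma \ref{lem:basic}(4) again. Hence the long exact sequence is natural. In particular, its boundary maps do not depend on the model.

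In general, regard $q$ as a single first-order structure. By the calculus of fractions, being a Verdier quotient is a first-order property of $q_e$. So $q$ is the $\aleph_1$-filtered union of countable elementary substructures that satisfy the hypothesis, and $\D_\cS$ is the union of their kernels. Take the colimit of their long exact sequences.
\end{proof}

\section{Derivators with no model or with several models}\label{sec:examples}

\subsection{Gluing along locally defined bimodules}

Let $\mu$ be a regular infinite cardinal, viewed as a poset. A \emph{presheaf} means a functor from $\mu^\op$ to $\Q$-vector spaces. Let $\underline\Q$ be the constant presheaf. Let $h_i$ be the projective presheaf represented by $i$, with value $\Q$ at $\alpha\le i$ and $0$ elsewhere. The presheaves
\[ B_m=\bigoplus_{i_0<\dots<i_m}h_{i_0} \]
form a projective resolution of $\underline\Q$, since $B_\bullet(\alpha)$ is the chain complex of the simplex with vertex set $\{i\ge\alpha\}$. We use the following theorem.

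\begin{theorem}[Mitchell \cite{Mit}]\label{thm:mitchell}
The projective dimension of $\underline\Q$ is $n+1$ if $\mu=\aleph_n$ with $n$ finite, and is infinite if $\mu>\aleph_\omega$.
\end{theorem}

For $\ell\ge0$, let $\cR$ be the $\Q$-linear category $v_0\to v_1\to\dots\to v_\ell$ in which consecutive arrows compose to zero. A covariant $\cR$-module $V$ is a complex in degrees $0,\dots,\ell$. Let $S$ be the simple module at $v_0$. It has a projective resolution with terms $\cR(v_m,-)$, so
\[ \RHom_\cR(S,V)\simeq\big[V(v_0)\to\dots\to V(v_\ell)\big]. \]

A \emph{bimodule} means a complex of presheaves of covariant $\cR$-modules. For a bimodule $E$, form the upper triangular dg category with objects $\alpha<\mu$ and $v_0,\dots,v_\ell$. It contains $\Q\mu$ and $\cR$ as full subcategories, and has
\[ \Hom(\alpha,v_m)=E(\alpha,v_m),\qquad\Hom(v_m,\alpha)=0. \]
Let $\cC(E)$ be its dg category of perfect modules. We use the same notation for bimodules defined only on an initial segment $[0,\alpha]$.

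Put $N=\underline\Q\otimes S$, and let $N'$ be another bimodule concentrated in degree $0$. The fibre $E_s$ of a morphism $s\colon N\to N'[3]$ has cohomology $N$ in degree $0$ and $N'$ in degree $-2$. Every bimodule with this cohomology is of that form.

On $[0,\alpha]$ we have $\underline\Q=h_\alpha$. So the space of morphisms $N\to N'[3]$ over $[0,\alpha]$ has homotopy groups $\pi_m=\Ext^{3-m}_\cR(S,N'(\alpha))$. Suppose that
\begin{equation}\label{eq:vanish}
\Ext^1_\cR(S,N'(\alpha))=\Ext^2_\cR(S,N'(\alpha))=0\quad\text{for all }\alpha,
\end{equation}
and fix $c\in\lim_\alpha\Ext^3_\cR(S,N'(\alpha))$. Let $T_\alpha$ be the component of this space given by $c_\alpha$. It is $2$-connected. Let $\widetilde\mu\to\mu$ be the right fibration classified by $\alpha\mapsto T_\alpha$. We obtain a functor
\begin{equation}\label{eq:diagram}
\widetilde\mu\to\Catex,\qquad(\alpha,s)\mapsto\cC(E_s),
\end{equation}
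with fully faithful transition functors.

For $\alpha\le\beta$, the mapping space from $(\alpha,s)$ to $(\beta,s')$ is a space of paths in $T_\alpha$. It is therefore nonempty and simply connected. So $\widetilde\mu\to\mu$ induces an equivalence of homotopy $(2,1)$-categories. Since $\TDer$ is a $(2,1)$-category, the composite of \eqref{eq:diagram} with $\Der$ factors, essentially uniquely, through a functor $\mu\to\TDer$. We denote its colimit by $\D_c$. The construction gives the following.

\begin{lemma}\label{lem:Dc}
\leavevmode
\begin{enumerate}
\item $\D_c$ is a triangulated derivator, and $\D_c(e)$ is the union of full subcategories $\Ho\cC(E_s)$ with $s\in T_\alpha$. It contains $\Q\mu$ and $\cR$ as full graded subcategories. The graded bimodule $\Hom^*(\alpha,v_m)$ is $N\oplus N'[2]$.
\item If $s\colon N\to N'[3]$ is defined over all of $\mu$ and induces $c$, then $\Der(\cC(E_s))\simeq\D_c$.
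\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the identification of $H^*(E_s)$ with $N\oplus N'[2]$ is natural in $(\alpha,s)$. For (2), $s$ defines a section of $\widetilde\mu\to\mu$, and $\cC(E_s)$ is the colimit of \eqref{eq:diagram} along this section.
\end{proof}

\subsection{A derivator without a model}

\begin{theorem}\label{thm:nomodel}
For every regular cardinal $\mu\ge\aleph_3$, there is a $\Q$-linear triangulated derivator of size $\mu$ whose underlying triangulated category is not topological.
\end{theorem}

\begin{proof}
Take $\ell=3$ and $N'=(B_3\to B_2\to B_1\to B_0)$. Then \eqref{eq:vanish} holds and $\Ext^3_\cR(S,N'(-))=\underline\Q$. Take $c=1$. The derivator $\D_c$ has size $\mu$.

In a pretriangulated dg category containing $\cR$ as a full dg subcategory, $t\mapsto\Hom(t,-)|_\cR$ identifies the subcategory generated by the $v_m$ with the opposite of the category of perfect $\cR$-modules. So this subcategory contains a unique object $t$ with $\Hom^*(t,-)|_\cR\cong S$. This characterization of $t$ uses only the triangulated category. By the Yoneda lemma,
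\[ \Hom(y,t)\simeq\RHom_\cR\big(S,\Hom(y,-)|_\cR\big) \]
for every object $y$. When $\Hom(\alpha,-)|_\cR\simeq E_s(\alpha)$, this and \eqref{eq:vanish} give an exact sequence
\[ 0\to H^0\Hom(\alpha,t)\to\Hom_\cR(S,S)=\Q\xrightarrow{\;s_\alpha\;}\Ext^3_\cR(S,N'(\alpha))=\Q. \]
In particular, there is no nonzero morphism $\alpha\to t$ in $\D_c(e)$.

Suppose that $\D_c(e)$ is the homotopy category of a stable $\infty$-category. Its Hom groups are rational, so we may take this to be a dg category over $\Q$. The full dg subcategories on the objects $\alpha$ and on the objects $v_m$ have cohomology in degree $0$. Hence they are quasi-equivalent to $\Q\mu$ and $\cR$. By Lemma \ref{lem:Dc}(1), the bimodule between them is $E_s$ for some $s\colon N\to N'[3]$ defined over all of $\mu$. The exact sequence shows that $s_\alpha\ne0$.

By adjunction, $s$ is a morphism
\[ \underline\Q\to[B_3\to B_2\to B_1\to B_0] \]
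in the derived category of presheaves, with $B_0$ in degree $0$. Its composite with the augmentation is the nonzero scalar $s_\alpha$. Thus $\underline\Q$ is a summand of a complex of projectives in degrees $-3,\dots,0$, and has projective dimension at most $3$. This contradicts Theorem \ref{thm:mitchell}.
\end{proof}

\subsection{A derivator with two models}

\begin{theorem}\label{thm:twomodels}
There are pretriangulated dg categories over $\Q$ of size $\aleph_2$ that have equivalent derivators but are not equivalent as $\infty$-categories.
\end{theorem}

\begin{proof}
Take $\mu=\aleph_2$, $\ell=0$ and $N'=M=\ker(B_2\to B_1)$. All higher Ext groups over $\cR=\Q$ vanish, so \eqref{eq:vanish} holds and $c=0$. Let $s\in\Ext^3(\underline\Q,M)$ be the class of
\[ 0\to M\to B_2\to B_1\to B_0\to\underline\Q\to0. \]
It is nonzero, as otherwise $\underline\Q$ would have projective dimension at most $2$. By Lemma \ref{lem:Dc}(2), $\Der(\cC(E_0))\simeq\Der(\cC(E_s))$.

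Suppose that $\theta\colon\cC(E_0)\to\cC(E_s)$ is an equivalence. In either category, let $\cN$ be the thick subcategory generated by the objects $\alpha$. Every object $y$ lies in a triangle $V\otimes v_0\to y\to a$, with $a\in\cN$ and $V$ a finite-dimensional complex. The spaces $M(\alpha)$ are infinite-dimensional. Hence $y\in\cN$ if and only if $\Hom^*(z,y)$ is finite-dimensional for all $z$. So $\theta$ preserves $\cN$ and its left orthogonal, which is generated by $v_0$. After a shift we may assume $\theta(v_0)\cong v_0$. Then $\theta$ induces an autoequivalence of the derived category of $\cN$ that carries $E_0$ to $E_s$.

The module $E_0=\underline\Q\oplus M[2]$ has a nonzero summand $G=\underline\Q$ with two properties:
\begin{enumerate}
\item[(a)] $H^*G(a)$ is finite-dimensional for every $a\in\cN$;
\item[(b)] $\RHom(G,a)=0$ for every $a\in\cN$.
\end{enumerate}
Here (b) holds because $\RHom(\underline\Q,h_i)=\holim_\alpha h_i(\alpha)$ and $h_i(\alpha)=0$ for $\alpha>i$. Therefore $E_s$ also has a nonzero summand $G$ satisfying (a) and (b). Put $M_1=H^{-2}G\subseteq M$. As $\underline\Q$ is indecomposable, $H^0G$ is $0$ or $\underline\Q$.

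If $H^0G=0$, then $G=M_1[2]$. The nonzero subpresheaf $M_1\subseteq B_2$ maps nontrivially to some $h_i$, contradicting (b).

If $H^0G=\underline\Q$, the complementary summand is concentrated in degree $-2$. So $s$ comes from $\Ext^3(\underline\Q,M_1)$. By (a), $M_1$ is the pointwise dual of the direct system $M_1^*$. Hence $\Ext^3(\underline\Q,M_1)$ is dual to the third derived colimit of $M_1^*$, which vanishes because filtered colimits are exact. This contradicts $s\ne0$.
\end{proof}

\section{Derivators on infinite shapes}\label{sec:large}

Triangulated derivators on all small categories, or on all $\kappa$-small categories, are defined by the same axioms. The first axiom is then required for all coproducts in the domain. In this section $\Der$ is evaluated on these larger domains too.

We use the following consequence of the universal property of spectra \cite{Hel97,Cis08}; see also \cite[Appendix A]{CT}. Let $\D$ be a triangulated derivator on all small categories, $\cP$ a small category and $X\in\D(\cP)$. Then there is a cocontinuous morphism $\Der(\Fun(\cP^\op,\Sp))\to\D$ sending the stable Yoneda diagram to $X$.

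\begin{theorem}\label{thm:large}
Let $\D$ be a triangulated derivator on all small categories, with $\D(e)$ well generated. Then $\D$ is equivalent to the derivator of a presentable stable $\infty$-category.
\end{theorem}

\begin{proof}
Choose a regular cardinal $\kappa$ such that the essentially small subcategory $\cS$ of $\kappa$-compact objects generates $\D(e)$.

Starting from $P_0=\emptyset$, we construct small posets $P_n$ and objects $X_n\in\D(P_n)$ with values in $\cS$. At each step we solve simultaneously all problems with $K$ finite and $y\in\cS$. The proof of Lemma \ref{lem:attach} applies, with $\infty_!w$ replaced by the coproduct of the corresponding objects over all problems. Let $i_n\colon P_n\to\cP=\bigcup_nP_n$ be the inclusions. Let $X$ be the homotopy colimit of the sequence $(i_n)_!X_n$ in the triangulated category $\D(\cP)$. Then $X|_{P_n}\cong X_n$, compatibly in $n$. So on finite shapes $X$ defines a saturated morphism $\Der(\cP)\to\D_\cS$. By Proposition \ref{prop:saturated}, $\cC=\cG[W^{-1}]$ is stable, with $\Ho(\cC)\simeq\cS$. Since $\cS$ has $\kappa$-small coproducts, $\cC$ has $\kappa$-small colimits.

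Put $\cM=\Fun(\cP^\op,\Sp)$, and let $L\colon\Der(\cM)\to\D$ be the cocontinuous morphism associated with $X$. Let $h\colon\cG\to\cM$ take colimits of the Yoneda diagram. Then $L\Der(h)\cong\Phi$ on finite shapes by \eqref{eq:natural}. Localize $\cM$ at the set $h(W)$ and its shifts. Then $h$ descends to a functor $\sigma$ on $\cC$, which is exact by Lemma \ref{lem:pushout}. Localize further at the maps $\bigoplus_i\sigma(x_i)\to\sigma(\bigoplus_ix_i)$ for $\kappa$-small families in $\cC$, and call the result $\cM'$. All these maps are inverted by $L$, so $L$ descends to a cocontinuous morphism on $\Der(\cM')$. The functor $\cC\to\cM'$ preserves $\kappa$-small colimits, and hence extends to a colimit-preserving functor on $\Ind_\kappa(\cC)$. We obtain a cocontinuous morphism
\[ F\colon\Der(\Ind_\kappa\cC)\to\D \]
such that $F_e$ restricts to the equivalence $\Ho(\cC)\simeq\cS$.

On both sides, the restricted Yoneda functor to the category of functors $\cS^\op\to\mathsf{Ab}$ preserving $\kappa$-small products is homological and preserves coproducts \cite[Chapter 6]{Nee}. Therefore $\Hom(x,y)\to\Hom(Fx,Fy)$ is bijective for $x\in\cC$ and all $y$, and then for all $x$ and $y$. The image of $F_e$ is a localizing subcategory containing $\cS$, so $F_e$ is an equivalence.

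For a small category $J$, the objects $j_!x$ generate the source of $F_J$ as a localizing subcategory. As $F$ commutes with $j_!$ and $j^*$, the functor $F_J$ is fully faithful. It has a right adjoint by Brown representability. An object killed by this adjoint is right orthogonal to all $j_!Fx$, and hence is zero. Thus $F_J$ is an equivalence.
\end{proof}

Allowing infinite shapes is not enough by itself.

\begin{proposition}\label{prop:largeexample}
For every uncountable regular cardinal $\kappa$, there is a triangulated derivator on all $\kappa$-small categories whose underlying triangulated category is not topological.
\end{proposition}

\begin{proof}
Use the diagram \eqref{eq:diagram} from Theorem \ref{thm:nomodel}, with $\mu\ge\max(\kappa,\aleph_3)$. Choose $\lambda\ge\mu$ with $\lambda^{<\kappa}=\lambda$. Let $\Sp^\lambda$ consist of the spectra whose homotopy groups have cardinality at most $\lambda$. It has $\kappa$-small limits and colimits. Put
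\[ \cC^\vee=\Fun^{\mathrm{ex}}(\cC,\Sp^\lambda). \]
Then $\cC\mapsto\cC^{\vee\vee}$ is a covariant functor. Its values have $\kappa$-small limits and colimits, and the induced functors preserve them. For the categories in \eqref{eq:diagram}, the natural functor $\cC\to\cC^{\vee\vee}$ is fully faithful, by the Yoneda lemma applied twice.

As before, the diagram $(\alpha,s)\mapsto\Der(\cC(E_s)^{\vee\vee})$ descends to $\mu$. Its colimit is $\kappa$-filtered and the transition morphisms commute with Kan extensions. So the colimit is a triangulated derivator on $\kappa$-small categories. Its underlying category contains $\D_c(e)$ as a full triangulated subcategory, and therefore is not topological.
\end{proof}

\begin{remark}
For inaccessible $\kappa$, Proposition \ref{prop:largeexample} gives a derivator on all small categories of the universe $V_\kappa$, but its Hom sets are not $\kappa$-small. We do not know whether a locally small triangulated derivator on all small categories must have a model when it is not well generated.
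\end{remark}

\end{document}
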